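\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\newcommand{\U}{\mathrm U}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frk}{\mathfrak k}
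\newcommand{\frp}{\mathfrak p}
\newcommand{\frt}{\mathfrak t}
\newcommand{\frh}{\mathfrak h}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\tG}{\tilde G}
\newcommand{\tK}{\tilde K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}

\begin{document}
\title{Harmonic Spinors on Compact Locally Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Riemannian symmetric space of noncompact type has compact spin quotients with harmonic spinors, and that their number can grow at least like the square root of the volume. In particular, there are closed hyperbolic manifolds with harmonic spinors in every dimension $n\ge2$. Every closed arithmetic hyperbolic manifold of even dimension has a finite cover with harmonic spinors, and so has every closed manifold covered by $\mathbb HH^n$, $n\ge2$, or by the Cayley hyperbolic plane.
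\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

We look for harmonic spinors on compact quotients of a Riemannian symmetric space $M=G/K$ of noncompact type. Goette and Semmelmann showed in \cite{GS} that the square integrable harmonic spinors on $M$ itself belong to the Harish-Chandra parameter $\rho_\frk$, half the sum of the positive roots of $K$. They exist only if $\rho_\frk$ is $\frg$-regular, which means that all irreducible factors of $M$ are of the form $\U(p,q)/\U(p)\times\U(q)$ with $p+q$ odd. For any other $M$, the $\hat A$-genus of every compact quotient vanishes. The problem is whether some compact quotient has harmonic spinors nevertheless.

We show that compact quotients can have harmonic spinors even when $\rho_\frk$ is singular. If $\rk G=\rk K$, the equivariant $\hat A$-genus of the compact dual is a sum with one term for each Weyl chamber of $G$ inside a given chamber of $K$. No term is zero, because $\rho_\frk$ is $\frk$-regular. Singularity of $\rho_\frk$ only makes the terms cancel. With the help of Hilbert's reciprocity law, we find Hecke correspondences on compact quotients whose fixed points all contribute the \emph{same} term. A twist by the Cartan involution extends the argument to $\rk G>\rk K$. Here are the main results, where $D$ denotes the untwisted Dirac operator.

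\begin{theorem}\label{main}
Let $M$ be any Riemannian symmetric space of noncompact type. There are a constant $c>0$ and compact spin manifolds $X_j$ with universal cover $M$ such that $\vol(X_j)\to\infty$ and
\[
\dim\ker D_{X_j}\ \ge\ c\,\vol(X_j)^{1/2}.
\]
In particular, for every $n\ge2$ there are closed hyperbolic spin $n$-manifolds with arbitrarily many linearly independent harmonic spinors.
\end{theorem}

For irreducible $M$ we obtain the exponent $\frac12+\epsilon$, where
\[
\epsilon:=\frac{2\rk K-\rk G}{2\dim G}\ \ge\ 0 .
\]
In many cases the commensurability class can be prescribed.

\begin{theorem}\label{covers}
Let $X$ be a compact manifold covered by an irreducible symmetric space $M=G/K$ of noncompact type. Assume one of the following:
\begin{enumerate}
\item $X$ is arithmetic, and $\frg_\C$ is simple of type $A_1$, $B_m$, $C_m$, $E_7$, $E_8$, $F_4$ or $G_2$;
\item $X$ is an arithmetic real hyperbolic manifold defined by a quadratic form;
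\item $G=\SU(p,q)$, and $X$ is arithmetic and defined by a Hermitian form over a CM field.
\end{enumerate}
Then $X$ has finite spin covers $X_j$ of unbounded degree with
\[
\dim\ker D_{X_j}\ \ge\ c\,\vol(X_j)^{1/2+\epsilon}\qquad\text{for some }c>0.
\]
\end{theorem}

Case (1) contains all arithmetic real hyperbolic manifolds of even dimension. For the other spaces $M$ in (1), arithmeticity is automatic by the theorems of Margulis, Corlette and Gromov--Schoen, see \cite{W}. For irreducible $M$, both theorems also hold for the Dirac operator twisted by any irreducible homogeneous bundle. As an application, we show that all limits of discrete series of $\Spin(2m,1)$ occur in $L^2$ of compact arithmetic quotients (Corollary~\ref{limits}).

The problem goes back to Hitchin's study of harmonic spinors in \cite{H}. On a closed hyperbolic surface they come from holomorphic sections of theta characteristics, and every odd spin structure has some. In dimension three, Lin and Lipnowski have studied small Dirac eigenvalues by means of the trace formula \cite{LiL}. The first closed hyperbolic $4$-manifold with harmonic spinors was found by Ratcliffe, Ruberman and Tschantz \cite{RRT}, who applied the $G$-spin theorem to an explicit isometry of the Davis manifold. This is the closest earlier result. We know of no earlier real hyperbolic example in dimension $n\ge5$, and of no earlier result for general $M$. For certain classical groups, automorphic forms with singular parameters can be obtained from theta series or from endoscopy. The prototypes are the dihedral forms of weight one, see Labesse and Langlands \cite{LL}.

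Several ingredients of the proof are borrowed. Besides \cite{RRT}, we draw on the use of twisted Lefschetz numbers to construct cohomology classes, due to Rohlfs and Speh \cite{RS} and to Borel, Labesse and Schwermer \cite{BLS}. Kionke and Schwermer obtained square root growth of first Betti numbers of hyperbolic $3$-manifolds in this way \cite{KS}. Our use of reciprocity is an elementary instance of the mechanism behind endoscopy (\cite{LL}, \cite{Ko}). The lattices in Theorem~\ref{main} come from Borel's construction \cite{B1}.

Section~1 contains the fixed point formula and its relation to $\rho_\frk$. In Section~2 we determine the fixed points for a class of arithmetic groups that we call admissible, and we count the resulting harmonic spinors. In Section~3 we exhibit admissible groups and deduce the two theorems. Section~4 identifies the representations involved when $M$ is real hyperbolic.

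\section{The Parameter $\rho_\frk$ and a Fixed Point Formula}

Let $M=G/K$ be irreducible of noncompact type, with base point $o$. The group $G$ is connected with finite centre, and its Lie algebra $\frg=\frk\oplus\frp$ is simple. Let $T$ be a maximal torus of $K$. The centralizer of its Lie algebra $\frt$ is a Cartan subalgebra $\frh=\frt\oplus\mathfrak a$ with $\mathfrak a\subset\frp$. We write $\rk G=\dim\frh$ and $k=\rk K=\dim\frt$. The Cartan involution permutes a suitable system of simple roots with $k$ orbits, so $2k\ge\rk G$.

Let $\tK\to K$ be the pull-back of $\Spin(\frp)\to\SO(\frp)$. It extends to a double cover $\tG\to G$ with kernel $\{\pm1\}$, which may be the trivial cover. The group $\tK$ acts on the complex spinor module $S$ of $\frp$ by a representation $\sigma$. We fix an irreducible unitary representation $(\tau,W)$ of $\tK$, and denote by $D_\tau$ the Dirac operator on
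\[
\cE:=\tG\times_{\tK}(S\otimes W).
\]
For trivial $\tau$ this is $D$. If $\Gamma\subset\tG$ is a torsion free cocompact lattice, then $\Gamma\backslash M$ is a compact spin manifold, to which $\cE$ and $D_\tau$ descend.

If $\rk G=\rk K$, let $\theta$ be the identity of $\tG$. Otherwise, let $\theta$ be the Cartan involution of $\tG$ that fixes $\tK$ pointwise. We call an element $h\in\tK$ over $T$ \emph{generic} if $\tr\tau(h)\ne0$ and $\alpha(h)^2\neq1$ for all nontrivial weights $\alpha$ of $T$ on $\frg_\C$. For generic $h$ we put
\[
t:=\theta\circ\Int(h).
\]
This automorphism acts by $-1$ on $\mathfrak a$, and with eigenvalues $\pm\alpha(h)$ on the weight space of $\alpha$. Its fixed subalgebra is therefore $\frt$. In particular, $t|_\frp$ does not have the eigenvalue~$1$, and $o$ is the only fixed point of $t$ in $M$.

The orthogonal map $-t|_\frp$ does not have the eigenvalue $-1$. So it belongs to $\SO(\frp)$, whatever the parity of $\dim M$, and its rotation angles $\phi_i$ lie in $(-\pi,\pi)$. Let $A\in\Spin(\frp)$ be a lift of $-t|_\frp$. Then $\tr_SA=\pm\prod_i2\cos(\phi_i/2)$, and hence
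\begin{equation}\label{nu}
\nu:=\frac{\tr_SA\cdot\tr\tau(h)}{\det(1-t|_\frp)}\ \ne\ 0 .
\end{equation}

The homomorphisms $A\sigma(\cdot)A^{-1}$ and $\sigma\circ t$ from $\tK$ to $\Spin(\frp)$ cover the same map to $\SO(\frp)$ and agree at $-1$. They coincide because $K$ is connected. Thus
\[
t\cdot[g,\psi]:=[\,t(g),(A\otimes\tau(h))\psi\,]
\]
defines a unitary action of $\tG\rtimes\langle t\rangle$ on $\cE$, where $\langle t\rangle$ is taken to be infinite cyclic. This action preserves the connection. Since $A$ covers $-t|_\frp$, the element $t$ changes the sign of Clifford multiplication, so
\begin{equation}\label{anti}
t\,D_\tau=-D_\tau\,t .
\end{equation}

The following is a variant of the Atiyah--Bott formula \cite{AB}. For odd dimensions compare Freed \cite{F}, and for Hecke operators compare Song \cite{So}.

\begin{proposition}\label{lefschetz}
Let $\Gamma\subset\tG$ be a torsion free cocompact lattice that is commensurable with $t(\Gamma)$. Let $V$ be a finite dimensional unitary representation of the group generated by $\Gamma$ and $t$, with $\tr_V(t)\ne0$. Assume that each element of $\Gamma t$ with a fixed point in $M$ is $\tG$-conjugate to $t$ and has the same trace on $V$ as $t$. Then $D_\tau\otimes1$ annihilates a nonzero $\Gamma$-invariant section of $\cE\otimes V$.
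\end{proposition}

\begin{proof}
Let $P$ be the operator induced by $D_\tau\otimes 1$ on $\Gamma\backslash M$. The finite sum
\[
\Phi\psi:=\sum_{\delta\in\Gamma t\Gamma/\Gamma}\delta\cdot\psi
\]
defines a bounded operator on $\Gamma$-invariant sections. By \eqref{anti}, it maps $\ker(P-\lambda)$ to $\ker(P+\lambda)$. Therefore $\tr(\Phi|_{\ker P})=\tr(\Phi e^{-sP^2})$ for all $s>0$.

Choose $\varphi\in C_c^\infty(M)$ with $\varphi\ge0$, $\varphi(o)>0$ and $\sum_{\gamma\in\Gamma}\varphi(\gamma x)=1$. If $p_s$ is the heat kernel of $D_\tau^2\otimes1$ on $M$, then
\[
\tr(\Phi e^{-sP^2})=\sum_{\delta\in\Gamma t\Gamma}\int_M\varphi(x)\,\tr\bigl(\delta\circ p_s(\delta^{-1}x,x)\bigr)\,dx .
\]
Let $s\to0$. The kernel $p_s$ satisfies a Gaussian estimate, and the number of $\delta$ with $d(o,\delta o)\le R$ grows at most exponentially in $R$. So only the finitely many $\delta$ with a fixed point $x_\delta$ in the support of $\varphi$ contribute to the limit.

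Each such $\delta$ is $\Gamma$-conjugate to an element of $\Gamma t$. By assumption, its fixed point is therefore unique and nondegenerate. The leading term of the heat kernel expansion (\cite{BGV}, Chapters 2 and 6) shows that its integral tends to
\[
\varphi(x_\delta)\,\frac{\tr(\delta|_{\cE_{x_\delta}\otimes V})}{\det(1-d\delta|_{x_\delta})}=\varphi(x_\delta)\,\nu\,\tr_V(t).
\]
Thus $\tr(\Phi|_{\ker P})=\nu\,\tr_V(t)\sum_\delta\varphi(x_\delta)$. The last sum is positive because $\delta=t$ occurs in it. By \eqref{nu}, $\ker P\ne0$.
\end{proof}

\begin{remark}
Let $\rk G=\rk K$, let $\tau$ be trivial, and let $h=\exp Y$ with $Y\in\frt$. By the Weyl denominator formula for $K$, the number $\nu$ equals
\[
\frac{\sum_{w\in W_\frk}\sign(w)\,e^{w\rho_\frk(Y)}}{\prod_{\alpha\in\Delta^+_\frg}\bigl(e^{\alpha(Y)/2}-e^{-\alpha(Y)/2}\bigr)}
\]
up to a fourth root of unity. This is Harish-Chandra's character formula for the parameter $\rho_\frk$. On the compact dual, $h$ has $|W_\frg/W_\frk|$ fixed points. Their contributions add up to the same expression with $W_\frg$ in place of $W_\frk$, which vanishes identically iff $\rho_\frk$ is $\frg$-singular. This is the criterion of \cite{GS}. The hypothesis of Proposition~\ref{lefschetz} rules out such a cancellation.
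\end{remark}

\section{Arithmetic Quotients and Harmonic Spinors}

In this section we verify the hypothesis of Proposition~\ref{lefschetz} for deep congruence subgroups of suitable arithmetic groups. We then vary $V$ to obtain many harmonic spinors.

\subsection*{a) Arithmetic Groups and their Spin Structures}

Let $F$ be a totally real number field with a real place $v_0$, adele ring $\A$ and finite adeles $\A_f$. Let $\bG$ be a simply connected semisimple anisotropic group over $F$ such that $\bG(F_{v_0})=G$ and such that $\bG(F_v)$ is compact for all other real places $v$. Congruence subgroups of $\bG(F)$ are then cocompact lattices in $G$, and $\bG(F)$ is dense in $\bG(\A_f)$ (\cite{PR}, Theorems 4.12 and 7.12). For a totally imaginary quadratic extension $E$ of $F$, let $\bT_E$ be the one dimensional $F$-torus of elements of norm one in $E$.

\begin{definition}
The group $\bG$ is \emph{admissible} if the following holds for some choice of $K$, $T$ and $E$.
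\begin{enumerate}
\item[(A1)] There is an $F$-torus $\bT\cong(\bT_E)^k$ in $\bG$ with $\bT(F_{v_0})=T$.
\item[(A2)] The automorphism $\theta$ of $G$ comes from an $F$-automorphism of $\bG$.
\item[(A3)] There is a topological central extension $\tG_\A$ of $G\times\bG(\A_f)$ by $\{\pm1\}$ that restricts to $\tG$ over $G$, together with a splitting over $\bG(F)$. Moreover, $\theta$ has a continuous lift to $\tG_\A$ that is compatible with the splitting and fixes the preimage of $\bT(\A_f)$ pointwise.
\end{enumerate}
\end{definition}

Condition (A3) takes care of the spin structure. If $\tG\to G$ is nontrivial, we obtain $\tG_\A$ from the following result.

\begin{theorem}[{\cite{D}; \cite{BD}, Theorem 4.7 and Section 10}]\label{deligne}
Let $\bG$ be simply connected and absolutely almost simple over a totally real field $F$. There is a topological central extension of $\bG(\A)$ by $\{\pm1\}$ with a splitting over $\bG(F)$, both functorial for $F$-automorphisms of $\bG$. At a real place $v$, its pull-back along a homomorphism $\SL(2,\R)\to\bG(F_v)$ attached to a long root is nontrivial.
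\end{theorem}

\begin{lemma}\label{spin}
Assume \textup{(A1)} and \textup{(A2)}. Then \textup{(A3)} holds, except possibly for the condition on $\bT(\A_f)$. It holds in full if $\rk G=\rk K$ or if the cover $\tG\to G$ is trivial.
\end{lemma}

\begin{proof}
If the cover is trivial, take the trivial extension. Otherwise $G$ is not simply connected. So $G$ is not a complex group, and $\bG$ is absolutely almost simple. In this situation $\pi_1(G)$ is cyclic, and some Cartan subgroup of $G$ has a long real root (\cite{A}). The extension in Theorem~\ref{deligne} therefore restricts to the unique connected double cover of $G$, which is $\tG$. It splits uniquely over the product of the compact groups $\bG(F_v)$, because these are simply connected. Dividing by this normal subgroup gives $\tG_\A$. If $\rk G=\rk K$, then $\theta$ and its lift are the identity.
\end{proof}

For the rest of this section, let $\bG$ be admissible. We regard $\bG(F)$ as a subgroup of $\tG_\A$. Let $\tG_f$ be the preimage of $\bG(\A_f)$, and let a bar denote the projection to $\bG(\A_f)$. The groups $\tG$ and $\tG_f$ commute because $G$ is connected. For a compact open subgroup $U\subset\tG_f$ with $-1\notin U$, put
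\[
\Gamma_U:=\{\,\gamma_\infty\in\tG\mid\gamma_\infty u\in\bG(F)\text{ for some }u\in U\,\}.
\]
This group projects isomorphically onto the congruence subgroup $\bG(F)\cap\bar U$. It is torsion free if $U$ is small.

Since $\bT(F)$ is dense in $T$, we can choose $z\in\bT(F)$ such that the square $h$ of a lift of $z$ to $\tK$ is generic. Then $t=\theta\circ\Int(z^2)$ is an $F$-automorphism of $\bG$. It acts on $\tG_\A$, preserves $\bG(F)$, and restricts on $\tG$ to the automorphism $t$ of Section~1. The lattice $t(\Gamma_U)=\Gamma_{t(U)}$ is commensurable with $\Gamma_U$.

On the preimage of the abelian group $T\times\bT(\A_f)$, the commutator is bimultiplicative with values $\pm1$. So squares are central in this preimage. Together with (A3), this shows that
\begin{equation}\label{fixes}
t\text{ fixes the preimage of }\bT(\A_f)\text{ pointwise.}
\end{equation}

\subsection*{b) The Fixed Points}

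The fixed group of a semisimple automorphism of a simply connected group is connected (\cite{St}, Theorem 8.1). Hence the fixed group of $t$ in $\bG$ is $\bT$. Conjugation on the coset $\bG t$ corresponds to the action $x\mapsto g\,x\,t(g)^{-1}$ of $\bG$ on itself. If $\Int(x)\circ t$ is semisimple, then the orbit of $x$ is closed (\cite{B2}, Theorem 9.2, applied in $\bG\rtimes\Aut\bG$). In particular, the orbit $\cO$ of $1$ is a closed subvariety of $\bG$, and
\[
\omega\colon\bG\to\cO,\qquad\omega(g):=g\,t(g)^{-1},
\]
is a principal $\bT$-bundle. We use the same notation $\omega(g)$ for $g\in\tG_\A$. Thus $g\,t\,g^{-1}=\omega(g)\,t$.

\begin{proposition}\label{key}
Let $U$ be sufficiently small, and let $\gamma_\infty\in\Gamma_U$ correspond to $\gamma\in\bG(F)$. If $\gamma_\infty t$ has a fixed point in $M$, then $\gamma\in\omega(\bG(F))$, and $\gamma_\infty t$ is $\tG$-conjugate to $t$.
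\end{proposition}

\begin{proof}
Fix a compact open subgroup $U_0\subset\tG_f$ with $-1\notin U_0$. We impose two smallness conditions on $U\subset U_0$, both independent of $\gamma$. Write $\gamma=\gamma_\infty u$ with $u\in U$.

\emph{Step 1: $\gamma$ lies in $\cO$.} Let $f=(f_1,\dots,f_r)$ generate the algebra of functions in $F[\bG]$ that are invariant under the action above. If $\gamma t$ fixes the point $g\cdot o$, then $g^{-1}\gamma\,t(g)\in K$. So at the place $v_0$, the value $f(\gamma)$ lies in the compact set $f(K)$. At any other real place it lies in the compact set $f(\bG(F_v))$, and its finite part lies in the compact set $f(\bar U_0)$. As $F$ is discrete and closed in $\A$, it follows that $f(\gamma)$ belongs to a finite set $\Sigma\subset F^r$ that does not depend on $U$.

We require that $f(\bar U)\subset\A_f^r$ contains no point of $\Sigma$ other than $f(1)$. Then $f(\gamma)=f(1)$. The automorphism $\Int(\gamma)\circ t$ fixes a point of $M$, so it is semisimple, and the orbit of $\gamma$ is closed. Invariant functions separate closed orbits, so $\gamma\in\cO(F)$. The fibre $Z:=\omega^{-1}(\gamma)$ is a $\bT$-torsor over $F$.

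\emph{Step 2: the finite places.} The morphism $\omega$ is smooth and surjective with geometrically connected fibres. By Lang's theorem and Hensel's lemma, it induces an open map $\bG(\A_f)\to\cO(\A_f)$ (\cite{C}, Theorem 4.5). Since $\cO$ is closed, $\cO(\A_f)$ carries the subspace topology. Put $U_1:=U_0\cap t^{-1}(U_0)$. We may then require that
\[
\bar U\cap\cO(\A_f)\subset\omega(\bar U_1).
\]
It follows that $\bar u=\omega(\bar u_1)$ for some $u_1\in U_1$. Thus $Z$ has points at all finite places. Both $u$ and $\omega(u_1)$ lie in $U_0$, which does not contain $-1$. So we even have
\begin{equation}\label{finite}
u=\omega(u_1)\qquad\text{in }\tG_f .
\end{equation}

\emph{Step 3: the real places $v\ne v_0$.} Here $\bG(F_v)$ is compact. Write a complex point $g$ of $Z$ in polar form $g=g_0\exp(iY)$, with $g_0\in\bG(F_v)$ and $Y$ in its Lie algebra. The complex conjugate $g_0\exp(-iY)$ lies in $Z$ as well, so $\exp(2iY)$ is fixed by $t$. By uniqueness of the polar form, $t(Y)=Y$. Hence $g_0\in Z(F_v)$.

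\emph{Step 4: the place $v_0$.} By (A1), the torsor $Z$ is given by equations
\[
N_{E/F}(x_i)=a_i,\qquad i=1,\dots,k,
\]
with $a_i\in F^\times$. We have shown that each $a_i$ is a local norm at all places except possibly $v_0$. By Hilbert reciprocity, it is a local norm at $v_0$ too. By Hasse's norm theorem, it is a norm from $E$. Therefore $\gamma=\omega(g)$ for some $g\in\bG(F)$.

\emph{Step 5: the sign.} The equation $\gamma=\omega(g)$ holds in $\tG_\A$, because the splitting is compatible with $t$. Write $g=g_\infty g_f$ with $g_\infty\in\tG$ and $g_f\in\tG_f$. Then
\[
\gamma_\infty u=\omega(g_\infty)\,\omega(g_f).
\]
Since $\omega(\bar g_f)=\bar u=\omega(\bar u_1)$, the element $u_1^{-1}g_f$ lies over $\bT(\A_f)$. Now \eqref{fixes} and \eqref{finite} give $\omega(g_f)=\omega(u_1)=u$. Hence $\gamma_\infty=\omega(g_\infty)$, that is, $\gamma_\infty t=g_\infty t\,g_\infty^{-1}$.
\end{proof}

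With $V$ trivial, Propositions \ref{lefschetz} and \ref{key} already show that $D_\tau$ has a nonzero kernel on $\Gamma_U\backslash M$.

\subsection*{c) Counting Harmonic Spinors}

The centralizer of $\bT$ is a maximal torus of $\bG$. A generic cocharacter of $\bT$ defines a $t$-stable system of positive roots. Let $N=\frac12(\dim G-\rk G)$ be their number and $2\rho_\frg$ their sum. We choose a Chevalley basis with root vectors $X_\beta$ and coroots $H_\beta$ over a number field that contains $F$ and splits this torus.

Infinitely many primes $\ell$ split completely in that field. For such an $\ell$ we embed the field into $\Q_\ell$, and denote by
\[
L=L_-\oplus L_0\oplus L_+
\]
the $\Z_\ell$-span of the basis, with its triangular decomposition. We fix an odd $\ell$ so large that
\begin{itemize}
\item $t(L)=L$, and $L=L^t\oplus L'$, where $L^t$ is the fixed part and $1-t$ is an automorphism of $L'\supset L_\pm$;
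\item $2\rho_\frg(H_\beta)$ is a unit in $\Z_\ell$ for every root $\beta$.
\end{itemize}
For large $j$, the sets $C_j:=\exp(\ell^jL)$ are $t$-stable compact open subgroups of $\bG(\Q_\ell)$. They satisfy $C_j=\exp(\ell^jL_-)\exp(\ell^j(L_0\oplus L_+))$. For large $a$ and $j\ge a$, the group $C_j$ is normal in $C_a$, and its cosets are the sets $\exp(Y+\ell^jL)$.

\begin{lemma}\label{local}
For all large $a$, we have $C_a\cap\cO(\Q_\ell)=\omega(C_a)$.
\end{lemma}

\begin{proof}
For small $Y\in L'$ and $Y_0\in L^t$, consider
\[
Y+Y_0\longmapsto\log\bigl(\exp(Y)\exp(Y_0)\exp(-tY)\bigr).
\]
The derivative at $0$ is $Y+Y_0\mapsto(1-t)Y+Y_0$, an automorphism of $L$. By the inverse function theorem, the map is a bijection of $\ell^aL$ for large $a$. So each $x\in C_a$ has the form $g\,x_0\,t(g)^{-1}$ with $g\in C_a$ and $x_0\in C_a\cap\bT(\Q_\ell)$. If $x$ lies in $\cO$, so does $x_0$. The tangent spaces of $\cO$ and $\bT$ at $1$ intersect trivially, so $1$ is isolated in $\cO\cap\bT$. Hence $x_0=1$ if $a$ is large.
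\end{proof}

\begin{theorem}\label{count}
Let $\bG$ be admissible, and let $\tau$ be an irreducible representation of $\tK$. There is a decreasing sequence of torsion free lattices $\Gamma_j\subset\tG$, normal in the first one and with trivial intersection, which project onto congruence subgroups of $\bG(F)$, such that on $X_j=\Gamma_j\backslash M$
\[
\dim\ker D_\tau\ \ge\ c\,\vol(X_j)^{1/2+\epsilon}\qquad\text{for some }c>0.
\]
\end{theorem}

\begin{proof}
Let $U$ be as in Proposition~\ref{key}, with $\Gamma_U$ torsion free. By strong approximation, the closure of the image of $\Gamma_U$ in $\bG(\Q_\ell)$ is open. Choose $a$ so large that this closure contains $C_a$ and that Lemma~\ref{local} applies. For $j\ge a$, let $\Gamma_j\subset\Gamma_U$ be the preimage of $C_j$. Now let $j>2a$. The finite group
\[
Q:=\Gamma_a/\Gamma_j=C_a/C_j
\]
acts unitarily on the kernel $\mathcal H$ of $D_\tau$ on $X_j$. Let $B\subset Q$ be the image of $\exp(\ell^a(L_0\oplus L_+))$.

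Let $\xi\colon L_0\to\Z_\ell$ be a $t$-invariant linear form with $\xi\equiv2\rho_\frg$ mod $\ell$. We extend it by zero on $L_+$. Then
\[
\chi_\xi(\exp Y):=e^{2\pi i\,\xi(Y)/\ell^j}
\]
is a $t$-invariant character of $B$. It determines $\xi$ modulo $\ell^{j-a}$, so we obtain $\ell^{(j-a-1)k}$ distinct characters.

We first show that each $\chi_\xi$ occurs in $\mathcal H$. Let
\[
V:=\{\,f\colon Q\to\C\mid f(gb)=\chi_\xi(b)f(g)\text{ for }b\in B\,\},
\]
with $Q$ acting by left translation and $t$ acting by $f\mapsto f\circ t^{-1}$. As a set with an action of $t$, the quotient $Q/B$ is $\ell^aL_-/\ell^jL_-$. Since $1-t$ is invertible on $L_-$, only the coset $B$ is fixed. Hence $\tr_V(t)=1$.

By Proposition~\ref{key} and Lemma~\ref{local}, an element of $\Gamma_at$ with a fixed point in $M$ is $\tG$-conjugate to $t$, and its image in $C_at$ is $C_a$-conjugate to $t$. So Proposition~\ref{lefschetz} applies to $\Gamma_a$ and $V$, and gives $(\mathcal H\otimes V)^Q\ne0$. By Frobenius reciprocity, there is a nonzero $\psi_\xi\in\mathcal H$ on which $B$ acts by $\chi_\xi$.

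Next, let $g=\exp(\ell^iY)$ with $Y\in L_-\setminus\ell L_-$ and $a\le i<j-a$. We claim that
\begin{equation}\label{orth}
g\psi_\xi\perp\psi_{\xi'}\qquad\text{for all }\xi,\xi'.
\end{equation}
Among the positive roots $\beta$ for which the coefficient of $X_{-\beta}$ in $Y$ is a unit, choose one of maximal height. Then $[Y,X_\beta]$ is a unit multiple of $H_\beta$ modulo $L_++\ell L$. The element $b:=\exp(\ell^{j-1-i}X_\beta)$ lies in $B$ and fixes $\psi_{\xi'}$. On the other hand, in $Q$ we have
\[
g^{-1}bg=\exp\bigl(\ell^{j-1-i}X_\beta-\ell^{j-1}[Y,X_\beta]\bigr)\in B .
\]
The value of $\chi_\xi$ on this element is a primitive $\ell$-th root of unity, because $\xi(H_\beta)$ is a unit. Thus $g\psi_\xi$ and $\psi_{\xi'}$ are eigenvectors of $b$ with different eigenvalues, which proves \eqref{orth}.

Let $\chi_\xi$ run through the distinct characters above, and let $g$ run through coset representatives of $\exp(\ell^aL_-)/\exp(\ell^{j-a}L_-)$. By \eqref{orth}, the vectors $g\psi_\xi$ are pairwise orthogonal. Therefore
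\[
\dim\mathcal H\ge\ell^{(j-2a)N+(j-a-1)k},\qquad\text{while}\qquad\vol(X_j)=\ell^{(j-a)\dim G}\vol(X_a).
\]
Since $(N+k)/\dim G=\frac12+\epsilon$, the lattices $\Gamma_j$ with $j>2a$ have the required properties.
\end{proof}

\begin{remark}
We do not claim that the exponent is optimal. However, the growth is sublinear for trivial $\tau$, unless $M$ is one of the spaces singled out in \cite{GS}. Indeed, the injectivity radius of $X_j$ tends to infinity, so
\[
\limsup_{j\to\infty}\frac{\dim\ker D_{X_j}}{\vol(X_j)}\le\tr p_s(o,o)\qquad\text{for every }s>0,
\]
where $p_s$ is the heat kernel of $D^2$ on $M$. The right hand side tends to zero as $s\to\infty$ if $D$ has no $L^2$-kernel on $M$.
\end{remark}

\section{Symmetric Spaces with Admissible Arithmetic Groups}

It remains to find admissible groups. We first construct one for each $M$, and then examine the groups in Theorem~\ref{covers}.

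\begin{proposition}\label{borel}
Every irreducible symmetric space of noncompact type is associated with an admissible group, with $F=\Q(\sqrt2)$ and $E=F(i)$.
\end{proposition}

\begin{proof}
Let $e_j,f_j$ be Chevalley generators of $\frg_\C$. After conjugation, the Cartan involution has the form $e_j\mapsto\pm e_{j'}$, $f_j\mapsto\pm f_{j'}$, where $j\mapsto j'$ is a diagram automorphism and the two signs agree (\cite{K2}, Section VI.8). It commutes with the conjugate linear involution given by $e_j\mapsto-f_j$, $f_j\mapsto-e_j$.

The fixed points of the latter in the split form over $\Q(i)$ are a $\Q$-form of the compact real form. This $\Q$-form decomposes as $\frk_\Q\oplus\mathfrak q_\Q$ under the Cartan involution. The standard Cartan subalgebra meets $\frk_\Q$ in a Cartan subalgebra $\frt_\Q$ of $\frk_\Q$, on which all roots take values in $i\Q$.

Let $d\in F$ be negative at $v_0$ and positive at the other real place. Following \cite{B1}, let $\bG$ be the simply connected $F$-group with Lie algebra
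\[
(\frk_\Q\otimes F)\oplus\sqrt d\,(\mathfrak q_\Q\otimes F).
\]
At $v_0$ this Lie algebra becomes $\frg$. At the other real place it is compact, so $\bG$ is anisotropic. The Cartan involution is defined over $F$, which gives (A2). Let $\bT$ be the torus with Lie algebra $\frt_\Q\otimes F$. The Galois group acts on its characters through the sign character of $E/F$, which gives (A1).

By Lemma~\ref{spin}, we only have to check that $\theta$ fixes the preimage of $\bT(\A_f)$ when $\rk G>\rk K$. On the preimage of $T\times\bT(\A_f)$, the map $\theta$ is multiplication by a continuous character $\chi$ with values $\pm1$. This character is trivial on $T$ and on $\bT(F)$. The torus $\bT$ is a rational variety and so has weak approximation. Hence it suffices to show that $\chi$ is trivial on $\bT(F_v)$ for almost all $v$.

As $\bG$ is simply connected, the sums $y$ over the $\theta$-orbits of simple coroots form a basis of the cocharacter lattice of $\bT$. Each $y$ defines an $F$-homomorphism $\bT_E\to\bT$, and together they identify $\bT$ with $(\bT_E)^k$.

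If $y$ belongs to the orbit of the simple root $\alpha$, then it is the coroot of a three dimensional simple subalgebra $\mathfrak l$. This subalgebra is generated by $X_{\pm\alpha}$ if $\theta\alpha=\alpha$, by $X_{\pm(\alpha+\theta\alpha)}$ if $\alpha+\theta\alpha$ is a root, and by $X_{\pm\alpha}+\theta X_{\pm\alpha}$ otherwise. In each case, the generators span two opposite weight spaces of $\bT$ in $\frk_\C$ or in $\frp_\C$. So $\mathfrak l$ is defined over $F$, and $\theta$ acts on it as $\Int(x)$, where $x=1$ or $x=y(i)$, respectively.

Let $\mathbf L\to\bG$ be the corresponding homomorphism from an $F$-form of $\SL(2)$. For almost all $v$, the group $\mathbf L(F_v)\cong\SL(2,F_v)$ is perfect. Over its image, the automorphisms $\theta$ and $\Int(x)$ of $\tG_\A$ differ by a character of $\mathbf L(F_v)$, so they agree there. Finally, $E$ contains a primitive eighth root of unity, and this has norm one. Hence $x$ is a square in $\bT(F)$, and it commutes with the preimage of $\bT(F_v)$. It follows that $\chi\circ y$ is trivial on $\bT_E(F_v)$ for each $y$.
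\end{proof}

\begin{lemma}\label{torus}
Let $\mathbf H$ be an anisotropic, simply connected, absolutely almost simple group of type $A_1$, $B_m$, $C_m$, $E_7$, $E_8$, $F_4$ or $G_2$ over a totally real field $F$. Then for some totally imaginary quadratic extension $E$, it has a maximal torus isomorphic to a power of $\bT_E$.
\end{lemma}

\begin{proof}
These groups have no outer automorphisms, and their centre has order at most two. The group $\mathbf H$ splits at almost all finite places. At the remaining ones, Kneser's theorem shows that it is determined by a Brauer class of order two, so it splits over every quadratic field extension. Choose $E$ totally imaginary and such that none of these places splits in $E$. Then $\mathbf H$ splits over all completions of $E$. By the Hasse principle for adjoint groups, it splits over $E$. For these facts see \cite{PR}, Chapter~6.

Intersect a Borel subgroup defined over $E$ with its Galois conjugate. The result is a connected solvable $F$-subgroup that contains a maximal torus. Its unipotent radical is trivial, because $\mathbf H$ is anisotropic. So it is a maximal $F$-torus that splits over $E$. By anisotropy again, the Galois involution fixes no nonzero character of this torus. It therefore acts on the character lattice as $-1$.
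\end{proof}

\begin{proposition}\label{list}
The manifolds in Theorem~\ref{covers} are defined by admissible groups.
\end{proposition}

\begin{proof}
In each case, $\pi_1(X)$ is commensurable with an arithmetic subgroup of a group $\bG$ as in Section~2\,a), see \cite{W}, Chapter~5.

In case (1), Lemma~\ref{torus} shows that $\rk G=\rk K$ and that (A1) holds. In case (3), we diagonalize the Hermitian form and take the diagonal torus. In both cases $\theta$ is the identity, and Lemma~\ref{spin} applies.

In case (2), we have $\bG=\Spin(q)$ for a quadratic form $q$ of signature $(n,1)$ at $v_0$. Even $n$ is covered by (1). For odd $n$, write $q=q'\oplus\langle-d\rangle$ with $q'$ positive definite at $v_0$. The reflection in the last coordinate induces a Cartan involution defined over $F$. Lemma~\ref{torus}, applied to $\Spin(q')$, gives (A1). Since $K=\Spin(n)$, the cover $\tG\to G$ is trivial, and Lemma~\ref{spin} applies again.
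\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{covers}]
For irreducible $M$, Theorem~\ref{main} follows from Proposition~\ref{borel} and Theorem~\ref{count}. In general we take products of the quotients of the irreducible factors. On a product, $D^2$ is the sum of the squares of the Dirac operators of the factors. So the dimension of its kernel is at least the product of the dimensions of their kernels.

For Theorem~\ref{covers}, take the lattices $\Gamma_j$ given by Proposition~\ref{list} and Theorem~\ref{count}. The elements of $\Gamma_j$ that act on $M$ as elements of $\pi_1(X)$ form a subgroup whose index is bounded independently of $j$. We pull back the spin structure and the harmonic spinors to the corresponding cover of $X$.
\end{proof}

\section{Minimal $K$-Types and Limits of Discrete Series}

For real hyperbolic spaces, we can say which representations of $G$ our harmonic spinors generate. The argument is the comparison of $K$-types used in \cite{P} and \cite{GS}, applied to a singular parameter.

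Let $G=\Spin(n,1)$ with $n\ge2$. Let $\eta$ be an irreducible representation of $\Spin(n-1)$ on which $-1$ acts nontrivially. Let $\pi_\eta$ be the principal series representation induced from $\eta$ with continuous parameter zero. For odd $n$ it is irreducible. For even $n$ it is the sum of two limits of discrete series $\pi^+$ and $\pi^-$, and all limits of discrete series of $G$ arise in this way. We need one fact from the classification of the unitary dual (\cite{T}): an irreducible unitary representation of $G$ on which $-1$ acts nontrivially belongs to the discrete series, or it is a constituent of a unitary principal series representation.

\begin{corollary}\label{limits}
Let $\bG=\Spin(q)$ be as in case \textup{(2)} of Proposition~\ref{list}. There are congruence subgroups $\Gamma_j\subset G$ of unbounded covolume such that every irreducible constituent of $\pi_\eta$ occurs in $L^2(\Gamma_j\backslash G)$ with multiplicity at least $c\,\vol(\Gamma_j\backslash G)^{1/2+\epsilon}$, for some $c>0$.
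\end{corollary}

\begin{proof}
Let $(\eta_1,\eta_2,\dots)$ be the highest weight of $\eta$. Put $\mu_i:=|\eta_i|-\frac12$, and append a last entry $0$ if $n$ is even. Then $\mu$ is the highest weight of a representation $\tau$ of $\SO(n)$, and $\pi_\eta$ has infinitesimal character $\lambda:=\mu+\rho_\frk$. We apply Theorem~\ref{count} to $\tau$. The extension $\tG_\A$ is trivial, so we may take $U\subset\bG(\A_f)$ and hence $\Gamma_j\subset G$.

Let $m_j(\pi)$ be the multiplicity of $\pi$ in $L^2(\Gamma_j\backslash G)$. By Parthasarathy's formula for $D_\tau^2$ (\cite{P}),
\[
\dim\ker D_\tau=\sum_\pi m_j(\pi)\,\dim\Hom_K(\pi,\sigma\otimes\tau),
\]
where $\pi$ runs over the irreducible unitary representations with the same Casimir eigenvalue as $\pi_\eta$. By the theorem of Huang and Pand\v zi\'c \cite{HP}, each $\pi$ that contributes has infinitesimal character $\lambda$. Also, $-1$ acts nontrivially on it. No discrete series representation has infinitesimal character $\lambda$, since $\lambda$ is singular for even $n$ and there is no discrete series for odd $n$. As $\lambda$ is real, the only unitary principal series representation with this infinitesimal character is $\pi_\eta$. So $\pi$ is a constituent of $\pi_\eta$. This proves the claim for odd $n$.

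Let $n=2m$. The parameter $\lambda$ lies on the wall between two chambers, with half sums of positive roots $\rho^\pm=(m-\frac12,\dots,\frac32,\pm\frac12)$. The representation $\pi^\pm$ has the minimal $K$-type
\[
\kappa^\pm=\lambda+\rho^\pm-2\rho_\frk=\mu+(\tfrac12,\dots,\tfrac12,\pm\tfrac12)
\]
with multiplicity one. Its other $K$-types are obtained from $\kappa^\pm$ by adding roots that are positive on $\rho^\pm$ (\cite{K1}, Theorem 12.26). On the other hand, $\kappa^\pm$ occurs once in $\sigma\otimes\tau$, namely in the half spin part $\sigma^\pm\otimes\tau$. All other highest weights of $\sigma\otimes\tau$ are obtained from $\kappa^\pm$ by subtracting such roots. Taking scalar products with $\rho^\pm$, we see that $\kappa^\pm$ is the only common $K$-type.

Thus $m_j(\pi^+)$ and $m_j(\pi^-)$ are the dimensions of the two chiral parts of $\ker D_\tau$. Their difference is the index of $D_\tau$. By Hirzebruch proportionality, the index is a multiple of $\prod_{\alpha\in\Delta_\frg^+}\langle\lambda,\alpha\rangle=0$ (\cite{AS}, Section~3). Hence $m_j(\pi^\pm)=\frac12\dim\ker D_\tau$.
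\end{proof}

\end{document}
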